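\documentclass[10pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\pg}[1][]{\medskip\refstepcounter{subsection}\noindent\textbf{\thesubsection.\ #1}\ }

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ag}{\mathfrak a}
\newcommand{\n}{\mathfrak n}
\newcommand{\lv}{\mathfrak l}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\Sc}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\hone}{\widehat{\mathbf 1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}

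\title{A closed formula for endoscopic transfer\\
\large $\xi$-stable facets and the inversion of orbital integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Endoscopic transfer for $p$-adic Lie algebras exists by the work of Waldspurger and Ng\^o, but the proof does not say what the transferred function is. We give a formula for it. The formula holds for every reductive group, every endoscopic datum, every test function and every residual characteristic. It shows that transfer raises the level by a bounded amount, and not at all when $p$ is large.

We deduce it from an inversion formula, which recovers a test function from its orbital integrals, up to a function whose orbital integrals vanish. This is an Euler--Poincar\'e sum over the building, in which the non-elliptic elements are weighted by the volumes of Arthur's polytopes. The proof carries the $\xi$-stability of Chaudouard and Laumon from Hitchin fibers to facets of the building.
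\end{abstract}

\tableofcontents

\section{Introduction}

\pg This article has two aims. The first is to invert, by a closed formula, the map that sends a test function on a reductive $p$-adic Lie algebra to its orbital integrals. The second is to deduce a closed formula for the endoscopic transfer of an arbitrary test function.

Both formulas are built from Arthur's weights. Both are proved with a local form of the $\xi$-stability that Chaudouard and Laumon introduced in \cite{CL1} to truncate Hitchin fibers.

\pg Let $F$ be a finite extension of $\mathbb Q_p$ whose residue field has $q$ elements. Let $G$ be a connected reductive group over $F$ and $H$ an endoscopic group of $G$. We write $\g$ and $\h$ for the $F$-points of their Lie algebras, and $\Sc(\g)$ for the space of locally constant functions with compact support. A function $f^H\in\Sc(\h)$ is a \emph{transfer} of $f\in\Sc(\g)$ if
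\begin{equation}\label{eq:transfer}
|D^H(Z)|^{1/2}\sum_{Z'}O_{Z'}(f^H)=\sum_X\Delta(Z,X)\,|D^G(X)|^{1/2}\,O_X(f)
\end{equation}
for every $G$-regular semisimple $Z\in\h$. Here $Z'$ runs over the conjugacy classes in the stable class of $Z$, and $X$ over the regular semisimple classes of $\g$. The symbols $O$, $D$ and $\Delta$ denote orbital integrals, Weyl discriminants and the transfer factor of Langlands and Shelstad \cite{LS}, without its discriminant term.

The fundamental lemma, proved by Ng\^o \cite{N}, identifies $f^H$ for one particular $f$. Its weighted form is now also a theorem \cite{CL2,HD}. Waldspurger \cite{W2} showed that the fundamental lemma implies the existence of $f^H$ for all $f$. His argument compares Shalika germs and does not exhibit $f^H$. Explicit transfers are known for special families, such as congruence lattices \cite{Fe} and Deligne--Lusztig functions \cite{KV}. We know of no earlier formula for a general $f$. An integrable solution of \eqref{eq:transfer} is easy to write down; the difficulty is to find a locally constant one.

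\pg We first describe our weights for $G=\mathrm{SL}(n)$. A regular semisimple $X\in\g$ splits $F^n$ into irreducible subspaces $V_1,\dots,V_m$. For $J\subset\{1,\dots,m\}$ put $V_J=\bigoplus_{j\in J}V_j$. Fix Haar measures on the $V_j$, and let the degree of a lattice be $\log_q$ of its volume. To a lattice $\Lambda\subset F^n$ we attach the polytope of those $\xi\in\mathbb R^m$ with $\sum_j\xi_j=0$ that satisfy
$$
\sum_{j\in J}\xi_j\ \geq\ \deg(\Lambda\cap V_J)-\frac{\dim V_J}{n}\deg\Lambda\qquad\text{for all }J.
$$
Up to the sign of $\xi$, these are the local analogues of the inequalities of \cite{CL1}. A facet $\sigma$ of the building is a chain of lattices. We let $\Pi_X(\sigma)$ be the convex hull of the polytopes of its members, and we call $\sigma$ \emph{$\xi$-stable} if $\xi$ is interior to $\Pi_X(\sigma)$.

For any $G$ there is a similar polytope $\Pi_X(\sigma)$ (see \S\ref{pg:polytope}). It lies in a vector space $\ag_X$, which is zero exactly when $X$ is elliptic. We put
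$$
v_\sigma(X)=\vol\Pi_X(\sigma),\qquad e(X)=(-1)^{\dim\ag_X}.
$$

\pg Let $r,s$ be integers with $r+s\geq0$. A facet $\sigma$ determines two Moy--Prasad lattices
$$
\ell_\sigma=\g_{\sigma,r+}\ \subset\ L_\sigma=\g_{\sigma,-s}.
$$
Let $V_\sigma$ be the space of functions on $L_\sigma/\ell_\sigma$, and let $V_{r,s}(\g)\subset\Sc(\g)$ be the sum of all the $V_\sigma$. Any test function belongs to $V_{r,s}(\g)$ for large $r$ and $s$. For a locally integrable function $\varphi$ put
$$
(E_\sigma\varphi)(X)=\frac{\one_{L_\sigma}(X)}{\vol(\ell_\sigma)}\int_{X+\ell_\sigma}\varphi(Y)\,dY.
$$
Let $\Phi$ be a measurable invariant function on $\g$ such that $|D^G|^{1/2}\Phi$ is locally bounded. We define
\begin{equation}\label{eq:I}
\I^G_{r,s}(\Phi)=\sum_{\sigma}\frac{(-1)^{\dim\sigma}}{\vol(G_\sigma/A_G)}\;E_\sigma\big(e\,v_\sigma\,\Phi\big)\ \in\ V_{r,s}(\g).
\end{equation}
The sum is over representatives of the finitely many $G$-orbits of facets, $G_\sigma$ is the stabilizer of $\sigma$, and $A_G$ is the maximal split central torus.

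\begin{theorem}\label{thm:A}
Let $f\in V_{r,s}(\g)$, and let $O(f)$ be the function $X\mapsto O_X(f)$. Then $\I^G_{r,s}(O(f))$ has the same orbital integrals as $f$.
\end{theorem}

For the elliptic part, the model is the Euler--Poincar\'e function of Kottwitz \cite{K1} and its generalization by Schneider and Stuhler \cite{SS}. Such functions have zero orbital integrals off the elliptic set. Meyer and Solleveld \cite{MS}, and Bezrukavnikov, Kazhdan and Varshavsky \cite{BKV}, go beyond that set by summing over large convex parts of the building. Our Lemma~\ref{lem:star} is a variant of their argument. The sign $e$ and the weights occur in Arthur's formula for supercuspidal characters \cite{A1} and in the local trace formula \cite{A2,W1}. Bezrukavnikov and Kazhdan \cite{BK} have proposed extending Arthur's formula to all characters by homological methods. The new step here is Proposition~\ref{prop:indep}. It lets us deform a large convex set into the $\xi$-stable locus, which depends only on $X$ and $\xi$.

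\pg Let $\rho(X)$ be the spectral radius of $X$ in a faithful representation of the group. For an integer $a$, let $\one_a$ denote multiplication by the characteristic function of $\{\rho\leq q^a\}$. Let $\hone_a$ be the conjugate of this operator by the Fourier transform. For $f\in\Sc(\g)$ and $G$-regular $Z\in\h$ put
$$
\Phi_f(Z)=\frac{1}{k(Z)\,|D^H(Z)|^{1/2}}\sum_X\Delta(Z,X)\,|D^G(X)|^{1/2}\,O_X(f),
$$
where $k(Z)$ is the number of conjugacy classes in the stable class of $Z$.

\begin{theorem}\label{thm:B}
There are integers $c$ and $c_0$, depending only on $H$ and on the normalization of the Fourier transform, with the following property. Let $a,b$ be integers with $a+b\geq c_0$. Suppose that $f\in\Sc(\g)$ is supported in $\{\rho\leq q^a\}$ and that $\hat f$ is supported in $\{\rho\leq q^b\}$. Then
$$
f^H=\hone_b\;\I^H_{b+c,\,a+c}(\Phi_f)
$$
is a transfer of $f$, and it belongs to $V_{b+c,a+c}(\h)$.

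When $p$ is large, in the sense that hypothesis $(\mathrm T)$ of \S\ref{pg:tame} holds for $G$ and $H$, one may take $c=c_0=0$ and omit $\hone_b$. In that case $f\mapsto\I^H_{r,s}(\Phi_f)$ is a linear transfer map from $V_{r,s}(\g)$ to $V_{r,s}(\h)$.
\end{theorem}

Every $f$ satisfies the hypothesis for large $a$ and $b$. The formula also gives a bound for $f^H$ that does not depend on the level of $f$ (Corollary~\ref{cor:bound}).

Theorem~\ref{thm:A} uses no endoscopy. Theorem~\ref{thm:B} uses the theorem of Waldspurger and Ng\^o, so it is not a new proof of the fundamental lemma or of the existence of transfer. For small $p$ our constants come from a compactness argument, and we do not compute them. We treat Lie algebras only.

\pg Section~\ref{sec:not} fixes notation. Section~\ref{sec:poly} attaches a polytope to each facet. Section~\ref{sec:canc} proves the two cancellations on which the argument rests. Section~\ref{sec:comp} compares a large ball of the building with an intersection of horoballs. Theorem~\ref{thm:A} is proved in Section~\ref{sec:inv}. Section~\ref{sec:level} bounds the level of a function in terms of its support and that of its Fourier transform. Theorem~\ref{thm:B} is proved in Section~\ref{sec:transfer}.

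\section{Notation and recollections}\label{sec:not}

\pg[Measures. ---] We identify groups with their $F$-points and write $gX$ for $\Ad(g)X$. The word \emph{regular} means regular semisimple. Let $\varpi$ be a uniformizer and put $D=D^G$. We fix Haar measures on $G$, on $A_G$ and on the maximal tori, the last compatibly with stable conjugacy. If $X$ is regular with centralizer $T$, then $O_X(f)=\int_{T\backslash G}f(g^{-1}X)\,dg$. Weyl's integration formula provides a measure $\mu$ on the set of regular conjugacy classes such that
\begin{equation}\label{eq:weyl}
\int_\g\varphi(X)\,dX=\int O_X(\varphi)\,d\mu(X).
\end{equation}

We fix a non-trivial additive character $\psi$ of $F$ and a non-degenerate invariant symmetric form on $\g$. We put $\hat f(Y)=\int f(X)\psi(\langle X,Y\rangle)\,dX$, with the self-dual measure. The annihilator of a lattice $L$ for $\psi(\langle\cdot,\cdot\rangle)$ is written $L^\perp$. We write $f\equiv f'$ if $\D(f)=\D(f')$ for every invariant distribution $\D$.

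On the Lie algebra of a maximal torus $T$ we have $\rho(X)=\max_\lambda|d\lambda(X)|$, where $\lambda$ runs over the characters of $T$ over $\overline F$. Thus $\rho$ does not depend on the faithful representation, and it takes the same value on matching elements of $\h$ and $\g$. It is continuous and homogeneous, it vanishes exactly on the nilpotent elements, and $\{\rho\leq q^a\}$ is open and closed.

\pg[The building. ---] Let $\B$ be the reduced Bruhat--Tits building, with its Euclidean metric. For $x\in\B$, the Moy--Prasad filtration \cite{MP} is the family of balls $\g_{x,t}=\{\|X\|_x\leq q^{-t}\}$ of an ultrametric norm, whose non-zero values form a discrete set. These norms satisfy $\|gX\|_{gx}=\|X\|_x$. Suppose that $x$ and $x+v$ lie in the apartment of a maximal split torus $S$, and let $X=\sum X_\alpha$ be the decomposition of $X$ into weight vectors for $S$. Then
\begin{equation}\label{eq:norm}
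\|X\|_{x+v}=\max_\alpha\,q^{-\alpha(v)}\|X_\alpha\|_x.
\end{equation}
Hence $\|\cdot\|_z\leq q^{O(\dist(x,z))}\|\cdot\|_x$, and a point is determined by its norm. The lattices $L_x=\{\|X\|_x\leq q^s\}$ and $\ell_x=\{\|X\|_x<q^{-r}\}$ depend only on the facet of $x$. We index $V$ and $E$ by points or by facets, as convenient.

Let $Q=LN$ be a parabolic subgroup with a Levi decomposition. Let $\B_L\subset\B$ be the union of the apartments of the maximal split tori of $L$. The Euclidean space $\ag_L=X_*(A_L/A_G)\otimes\mathbb R$ acts on $\B_L$ by translations, and $\B_L$ is the product of $\ag_L$ and the reduced building of $L$. Each $N$-orbit in $\B$ meets $\B_L$ in exactly one point. This defines a retraction $r_Q:\B\to\B_L$, which is $1$-Lipschitz and is an affine isometry on each facet.

\pg[Three estimates. ---] The first two are due to Harish-Chandra \cite{HC1}. For the third see \cite[\S\S18 and 20]{K2}; its analogue for groups is \cite[Lemma~4.2]{A2}.
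\begin{itemize}
\item[(H1)] For $f\in\Sc(\g)$ the function $|D(X)|^{1/2}O_X(f)$ is bounded.
\item[(H2)] The function $|D|^{-1/2-\varepsilon}$ is locally integrable on $\g$ for some $\varepsilon>0$.
\item[(H3)] Fix a maximal torus $T$, a point $y\in\B$ and a compact set $\Omega\subset\g$. If $X\in\mathrm{Lie}(T)$ is regular and $g^{-1}X\in\Omega$, then $\dist(gy,Ty)=O(d(X))$, where
$$d(X)=1+\big|\log|D(X)|\big|.$$
\end{itemize}

\pg[Euler integrals. ---] A vector-valued function $\phi$ on $\B$ is \emph{constructible} if each facet has a finite partition into relatively open convex polyhedra on which $\phi$ is constant. If $\phi$ also has compact support, we put $\int\phi\,d\chi=\sum_C(-1)^{\dim C}\phi(C)$, where $C$ runs over these polyhedra. This is integration against the Euler characteristic with compact supports. It satisfies Fubini's theorem for semi-algebraic maps. A bounded half-open interval has measure zero.

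\section{Polytope attached to a facet}\label{sec:poly}

\pg[The function $\Gamma$. ---] Let $M$ be a Levi subgroup and put $\ag=\ag_M$. In this section $R$ denotes a parabolic subgroup containing $M$, $P$ one with Levi factor $M$, and $Q$ a maximal proper one containing $M$. The open chambers $\ag_R^+\subset\ag_R$ form a complete simplicial fan in $\ag$. Its rays are the $\ag_Q^+$, and we let $\omega_Q$ be the unit vector of $\ag_Q^+$. We have $(\omega_Q,\omega_{Q'})\geq0$ whenever $Q$ and $Q'$ contain a common $P$.

A family of real numbers $\eta=(\eta_Q)$ determines a function $h_\eta$ on $\ag$ that is linear on each closed chamber and satisfies $h_\eta(\omega_Q)=\eta_Q$. On the chamber of $P$ it has the form $(\cdot,Y_P)$. Let $\Pi(\eta)$ be the convex hull of the points $Y_P$. Put
$$
\Gamma(\eta)=\sum_{R}(-1)^{\dim\ag_R}\prod_{Q\supset R}\one[\eta_Q<0].
$$
The next lemma is a form of the combinatorial lemma of Langlands (cf.\ \cite[\S3]{A2}).

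\begin{lemma}\label{lem:gamma}
\begin{enumerate}
\item If $0\notin\Pi(\eta)$, then $\Gamma(\eta)=0$.
\item If $h_\eta$ is convex, then $\Gamma(\eta)$ is $1$ when all $\eta_Q\geq0$, and $0$ otherwise.
\item If $h_\eta$ is concave, then $\Gamma(\eta)$ is $(-1)^{\dim\Pi(\eta)}$ when $0$ lies in the relative interior of $\Pi(\eta)$, and $0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
The fan triangulates the unit sphere. The open cone $U=\{h_\eta<0\}$ retracts by deformation onto the subcomplex spanned by the vertices with $\eta_Q<0$. Hence $\Gamma(\eta)$ equals $1$ minus the ordinary Euler characteristic of $U$.

In case 1, choose $\lambda$ with $(\lambda,Y_P)<0$ for all $P$. Then $h_\eta$ decreases in the direction $\lambda$, so $U$ is star-shaped about $\lambda$. In case 2, $U$ is convex, and it is empty exactly when all $\eta_Q\geq0$.

In case 3, $U$ is the complement of the convex cone $C=\{\lambda:(\lambda,Y_P)\geq0\text{ for all }P\}$. If there is $\lambda\in C$ with $-\lambda\notin C$, then $U$ is star-shaped about $-\lambda$. Otherwise $C$ is a linear subspace, which happens exactly when $0$ is in the relative interior of $\Pi(\eta)$. Then $U$ is homotopy equivalent to a sphere of dimension $\dim\Pi(\eta)-1$.
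\end{proof}

The proof of the next lemma uses the Harder--Narasimhan point of \cite{CL1}.

\begin{lemma}\label{lem:HN}
Suppose that $\alpha(Y_P)\geq m>0$ for every $P$ and every root $\alpha$ of $A_M$ in $N_P$. Then $h_\eta$ is convex. If moreover $v\in\ag$ lies outside $\Pi(\eta)$, there is $Q$ such that $(\omega_Q,v)>\eta_Q$ and $\alpha(v)\geq m$ for all roots $\alpha$ in $N_Q$.
\end{lemma}

\begin{proof}
For adjacent $P$ and $P'$, the vector $Y_P-Y_{P'}$ is normal to their common wall. By hypothesis it points strictly to the side of $P$. So $h_\eta$ is strictly convex across each wall, and our fan is the normal fan of $\Pi(\eta)$.

Let $z$ be the point of $\Pi(\eta)$ nearest to $v$, and let $R\neq G$ be such that $v-z\in\ag_R^+$. Then $z$ is in the convex hull of the $Y_P$ with $P\subset R$. The roots in $N_R$ are therefore at least $m$ on $z$, and hence on $v$. Any $Q\supset R$ will do, because $(\omega_Q,z)=\eta_Q$ and $(\omega_Q,v-z)>0$.
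\end{proof}

\pg[$\xi$-stable facets. ---]\label{pg:polytope} Let $X$ be regular, with centralizer $T$. Let $M$ be the centralizer of the maximal split subtorus of $T$, and put $\ag=\ag_X=\ag_M$. Choose a projection $H_M:\B_M\to\ag$ for the product decomposition of $\B_M$; it is unique up to a translation. For each $P$ put $H_P=H_M\circ r_P$.

There is a homomorphism $H_T:T/A_G\to\ag$ such that $H_P(\tau x)=H_P(x)+H_T(\tau)$. Its kernel is compact and its image is a lattice. We normalize the Haar measure on $\ag$ so that the covolume of this lattice equals the volume of the kernel. In particular, for elliptic $X$ the point $\ag$ has volume $\vol(T/A_G)$.

Choose $y\in\B_M$ with $H_M(y)=0$, and consider the Busemann functions
$$
b_Q(x)=\lim_{t\to+\infty}\big(t-\dist(x,y+t\omega_Q)\big).
$$
We have $b_Q(x)=(\omega_Q,H_P(x))$ when $P\subset Q$. For arbitrary $P$ we have $b_Q(x)\leq(\omega_Q,H_P(x))$, since $r_P$ is $1$-Lipschitz and fixes $\B_M$. So the family $\eta=(b_Q(x))$ has $Y_P=H_P(x)$, and $h_\eta$ is concave. The convex hull of the points $H_P(x)$ is therefore
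$$
\Pi_X(x)=\{\xi\in\ag:(\omega_Q,\xi)\geq b_Q(x)\text{ for all }Q\}.
$$

\begin{definition}
For a facet $\sigma$, let $\Pi_X(\sigma)$ be the convex hull of the polytopes $\Pi_X(x)$ with $x\in\bar\sigma$, and let $v_\sigma(X)$ be its volume in $\ag$. The facet $\sigma$ is \emph{$\xi$-stable} for $X$ if $\xi$ lies in the interior of $\Pi_X(\sigma)$.
\end{definition}

The function $v_\sigma$ is locally constant on the regular set, and $v_{g\sigma}(gX)=v_\sigma(X)$. For a special vertex it is Arthur's weight. Given a family of real numbers $\kappa=(\kappa_Q)$, we define a constructible function on $\B$ by
$$
\Gamma_\kappa(x)=\Gamma\big((b_Q(x)+\kappa_Q)_Q\big).
$$

\begin{lemma}\label{lem:facet}
Let $\xi\in\ag$ and $\kappa_Q=-(\omega_Q,\xi)$. Then $\int_\sigma\Gamma_\kappa\,d\chi$ equals $(-1)^{\dim\sigma+\dim\Pi_X(\sigma)}$ if $\xi$ is in the relative interior of $\Pi_X(\sigma)$, and $0$ otherwise.
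\end{lemma}

\begin{proof}
The $b_Q$ are affine on $\bar\sigma$, so $\Sigma=\{(x,\xi'):x\in\bar\sigma,\ \xi'\in\Pi_X(x)\}$ is a convex polytope. Its two projections are $\bar\sigma$ and $\Pi_X(\sigma)$. Its relative interior $\Sigma^\circ$ consists of the pairs with $x\in\sigma$ and $\xi'$ in the relative interior of $\Pi_X(x)$.

By Lemma~\ref{lem:gamma}(3), $\Gamma_\kappa(x)=(-1)^{\dim\Sigma-\dim\sigma}\one_{\Sigma^\circ}(x,\xi)$ for $x\in\sigma$. The fiber of $\Sigma^\circ$ over $\xi$ is empty unless $\xi$ is in the relative interior of $\Pi_X(\sigma)$. In that case it is a relatively open polytope of dimension $\dim\Sigma-\dim\Pi_X(\sigma)$.
\end{proof}

We call \emph{flat of $X$} any set $y+\ag$ with $y\in\B_M$.

\begin{lemma}\label{lem:tube}
Fix $s$. Every regular $X$ has a flat from which all points $x$ with $\|X\|_x\leq q^s$ are at distance $O(d(X))$. In particular $v_\sigma(X)=O(d(X)^{\dim\ag})$ for $X\in L_\sigma$.
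\end{lemma}

\begin{proof}
There are finitely many conjugacy classes of maximal tori, so we may fix $T$ and $y\in\B_M$. Any $x$ is at bounded distance from a point $gy$, and $\|X\|_x\leq q^s$ confines $g^{-1}X$ to a compact set. The orbit $Ty$ is at bounded distance from $y+\ag$, so (H3) gives the first assertion. The second follows because the $H_P$ are $1$-Lipschitz and agree on the flat.
\end{proof}

Together with (H2), this shows that the integrals in \eqref{eq:I} converge absolutely.

\section{Two cancellations}\label{sec:canc}

\pg[Towards a point. ---] From here to the end of Section~\ref{sec:inv} we fix integers $r,s$ with $r+s\geq0$.

\begin{lemma}\label{lem:star}
Let $x_0\in\B$ and $f\in V_{x_0}$. Let $K\subset\B$ be a compact polyhedral set that is star-shaped about $x_0$. Then
$$\int_K E_xf\,d\chi(x)=f.$$
\end{lemma}

\begin{proof}
We first show that $E_{x'}f=E_xf$ when $x'\in[x,x_0]$ is close enough to $x$. Take an apartment containing $x$ and $x_0$. Write $\g=\g^+\oplus\g^0\oplus\g^-$ according to the sign of the weights on $x_0-x$. By \eqref{eq:norm} our lattices split along this decomposition. Their components in $\g^0$ are the same at $x$ and $x'$, and
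$$
L_{x'}^+=L_x^+,\qquad \ell_x^+\subset\ell_{x'}^+\subset\ell_{x_0}^+,\qquad
\ell_{x'}^-=\ell_x^-,\qquad L_{x_0}^-\subset L_{x'}^-\subset L_x^-.
$$
As $f$ is invariant under $\ell^+_{x_0}$, its averages over $\ell_x$ and over $\ell_{x'}$ coincide. The support of this average projects into $L_{x_0}^-+\ell_{x'}^-\subset L_{x'}^-$. So multiplying it by $\one_{L_x}$ or by $\one_{L_{x'}}$ gives the same result.

For a facet $\tau$, let $\tau^\natural$ be the set of $x\neq x_0$ that enter or stay in $\tau$ when moved slightly towards $x_0$. These sets partition $\B\setminus\{x_0\}$, and $E_xf=E_\tau f$ on $\tau^\natural$. The set $\tau^\natural\subset\bar\tau$ lies in an apartment containing $x_0$. Each ray from $x_0$ in this apartment meets $K\cap\tau^\natural$ in a half-open interval or not at all. Hence $K\cap\tau^\natural$ has measure zero, and the integral reduces to $E_{x_0}f=f$.
\end{proof}

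\pg[Towards a parabolic subgroup. ---] Let $\D$ be any invariant distribution on $\g$. Put
$$
F_x(X)=\one_{L_x}(X)\,\frac{\D(\one_{X+\ell_x})}{\vol(\ell_x)}.
$$
Then $\D(E_x\varphi)=\int F_x\varphi$ and $F_{gx}(gX)=F_x(X)$. The functions $F_x$ are bounded uniformly in $x$.

\begin{lemma}\label{lem:const}
Let $Q=LN$ be a proper parabolic subgroup, and let $\lambda\in\ag_L$ be positive on the roots in $N$. Let $X\in\lv$ be regular in $\g$. For $y\in\B_L$ the sum $F^Q(y)=\sum_{x\in Ny}F_x(X)$ is finite, and $F^Q(y+\varepsilon\lambda)=F^Q(y)$ for all small $\varepsilon>0$.
\end{lemma}

\begin{proof}
The map $n\mapsto n^{-1}X-X$ is a homeomorphism from $N$ to $\n$ with constant Jacobian. Let $N_y$ be the stabilizer of $y$ in $N$. Up to a factor independent of $y$,
$$
F^Q(y)=\frac1{\vol(N_y)}\int_\n F_y(X+U)\,dU
=\frac{\one_{L_y}(X)}{\vol(N_y)}\;\D\big(\delta_{\bar\n\cap\ell_y}\otimes\delta_{X+\lv\cap\ell_y}\otimes\one_{\n\cap L_y}\big).
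$$
Here $\bar\n$ is the opposite nilradical and $\delta_C=\one_C/\vol(C)$.

Now replace $y$ by $y+\varepsilon\lambda$. The norm on $\lv$ does not change. The norm on $\n$ decreases slightly, so the closed ball $\n\cap L_y$ does not change. The norm on $\bar\n$ increases slightly, so the open ball $\bar\n\cap\ell_y$ does not change. Finally, $N_y$ is generated by the affine root subgroups of $N$ whose affine roots are non-negative at $y$, and this set of affine roots does not change.
\end{proof}

\begin{proposition}\label{prop:indep}
Let $X$ be regular. For every family $\kappa$ the function $x\mapsto F_x(X)\Gamma_\kappa(x)$ has compact support, and
$$
\Theta_\D(X)=\int_\B F_x(X)\,\Gamma_\kappa(x)\,d\chi(x)
$$
does not depend on $\kappa$.
\end{proposition}

\begin{proof}
If $F_x(X)\neq0$, then by Lemma~\ref{lem:tube} the point $x$ is at bounded distance from a point $y+v$ of a fixed flat. The points $Y_P$ of the family $(b_Q(x)+\kappa_Q)$ are then at bounded distance from $v$. If also $\Gamma_\kappa(x)\neq0$, Lemma~\ref{lem:gamma}(1) bounds $v$. So the support is compact.

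It is enough to compare two families $\kappa,\kappa'$ that differ at a single index $Q_1=LN$, where $L\supset M$. The difference $\phi=\Gamma_\kappa-\Gamma_{\kappa'}$ involves only the terms with $R\subset Q_1$. It is therefore a polynomial in functions $\one[b_Q<\text{constant}]$, where $Q$ and $Q_1$ contain a common $P$. For such a $Q$, the function $b_Q=(\omega_Q,H_P)$ is invariant under $N\subset N_P$. Hence $\phi$ is $N$-invariant, and Fubini's theorem for $r_{Q_1}$ gives
$$
\int_\B F_x(X)\phi(x)\,d\chi(x)=\int_{\B_L}F^{Q_1}(y)\phi(y)\,d\chi(y).
$$

Put $\lambda=\omega_{Q_1}$. For $y\in\B_L$ and $Q$ as above, $b_Q(y+t\lambda)=b_Q(y)+t(\omega_Q,\lambda)$ is non-decreasing in $t$. So $\phi(y+t\lambda)$ is a right-continuous step function of $t$. The same holds for $F^{Q_1}(y+t\lambda)$, by Lemma~\ref{lem:const}. On each line $y+\mathbb R\lambda$ the integrand is thus a finite linear combination of characteristic functions of bounded half-open intervals. The integral vanishes by Fubini's theorem.
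\end{proof}

\begin{corollary}\label{cor:theta}
For regular $X$ and almost every $\xi\in\ag_X$, we have the finite sum
\begin{equation}\label{eq:stable}
\Theta_\D(X)=e(X)\sum_{\sigma\ \xi\text{-stable}}(-1)^{\dim\sigma}F_\sigma(X).
\end{equation}
The function $\Theta_\D$ is invariant, and for every $\Phi$ as in \eqref{eq:I} we have
\begin{equation}\label{eq:dual}
\D\big(\I^G_{r,s}(\Phi)\big)=\int\Phi(X)\,\Theta_\D(X)\,d\mu(X).
\end{equation}
\end{corollary}

\begin{proof}
For \eqref{eq:stable}, apply Lemma~\ref{lem:facet} with $\xi$ outside the boundaries in $\ag_X$ of the countably many polytopes $\Pi_X(\sigma)$. The sum of $F_{\sigma'}(X)$ over the $\xi$-stable facets $\sigma'$ in the orbit of $\sigma$ is
$$
\frac1{\vol(G_\sigma/A_G)}\int_{T\backslash G}F_\sigma(g^{-1}X)\int_{T/A_G}\one\big[\xi\in\Pi_X(g\sigma)+H_T(\tau)\big]\,d\tau\,dg.
$$
The left side of \eqref{eq:stable} does not depend on $\xi$, so we may average over $\xi\in\ag_X/H_T(T)$. By our choice of measure on $\ag_X$, the inner integral has mean $v_{g\sigma}(X)=v_\sigma(g^{-1}X)$. Hence
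$$
\Theta_\D(X)=\sum_{\sigma\bmod G}\frac{(-1)^{\dim\sigma}}{\vol(G_\sigma/A_G)}\,O_X(e\,v_\sigma F_\sigma).
$$
Now \eqref{eq:dual} follows from \eqref{eq:weyl} and the identity $\D(E_\sigma\varphi)=\int F_\sigma\varphi$.
\end{proof}

\section{Comparison of two truncations}\label{sec:comp}

\pg Fix $x_0\in\B$. For $x\in\B$, let $\delta(x)$ be the dominant Weyl conjugate of the vector $x_0-x$, taken in any apartment containing both points. This vector-valued distance is $G$-invariant and Lipschitz as a function of the pair $(x,x_0)$.

Fix a dominant vector $\nu$ on which every positive root is at least $1$. For $t>0$, let $K_t$ be the set of $x$ such that $\delta(x)$ lies in the convex hull of the Weyl orbit of $t\nu$. It is compact, polyhedral and star-shaped about $x_0$. For a maximal parabolic subgroup $Q$, we compute $(\omega_Q,\nu)$ and $(\omega_Q,\delta(x))$ in the chamber of any minimal parabolic subgroup of $Q$.

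This section proves the following version, for points of the building, of Arthur's geometric lemma (\cite[Lemma~4.4]{A2}; see also \cite[\S22]{K2}).

\begin{proposition}\label{prop:geom}
There is a constant $C$, depending only on $G$ and $\nu$, with the following property. Let $X$ be regular, and let $x$ and $x_0$ be within distance $d\geq1$ of one flat of $X$. If $t\geq Cd$, then
$$
\one_{K_t}(x)=\Gamma_\kappa(x),\qquad\text{where}\quad\kappa_Q=b_{\bar Q}(x_0)+t(\omega_Q,\nu)
$$
and $\bar Q\supset M$ is the parabolic subgroup opposite to $Q$.
\end{proposition}

\pg[A lemma on distances. ---] Choose points $y$ and $y+v$ of the flat within distance $d$ of $x$ and $x_0$ respectively.

\begin{lemma}\label{lem:gap}
There is a constant $C'$, depending only on $G$, with the following property. If $Q\supset M$ is maximal and all roots in $N_Q$ are at least $C'd$ on $v$, then
$$(\omega_Q,\delta(x))=-b_Q(x)-b_{\bar Q}(x_0).$$
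\end{lemma}

\begin{proof}
Put $L=Q\cap\bar Q$. Write $x=nx'$ and $x_0=\bar nx_0'$, with $n\in N_Q$, $\bar n\in N_{\bar Q}$ and $x',x_0'\in\B_L$. The retractions are $1$-Lipschitz, so $x'$ and $x_0'$ are within distance $d$ of $y$ and $y+v$. Thus $n$ moves $y$ by at most $2d$, and the operator $\Ad(n)-1$ has norm at most $q^{O(d)}$ for $\|\cdot\|_y$.

This operator raises the weights of $A_M$ by non-empty sums of roots in $N_Q$. By \eqref{eq:norm} its norm at $y+v$, and hence at $x_0$, is at most $q^{O(d)-C'd}$. For large $C'$ this is less than $1$. Then $n$ preserves $\|\cdot\|_{x_0}$, so it fixes $x_0$. In the same way $\bar n$ fixes $x'$. The pairs $(x,x_0)$, $(x',x_0)$ and $(x',x_0')$ are therefore conjugate under $G$.

In an apartment of $\B_L$, the vector $x_0'-x'$ is conjugate under the Weyl group of $L$ to $v+O(d)$. It is thus positive on the roots in $N_Q$, and it can be made dominant by the Weyl group of $L$. Hence $(\omega_Q,\delta(x))=b_Q(x_0')-b_Q(x')$. Finally $b_Q(x')=b_Q(x)$, and $b_Q(x_0')=-b_{\bar Q}(x_0')=-b_{\bar Q}(x_0)$.
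\end{proof}

\pg[Proof of Proposition~\ref{prop:geom}. ---] Put $\eta_Q=b_Q(x)+\kappa_Q$ and $\eta'_Q=\eta_Q+(\omega_Q,v)$. Then $\eta'_Q=t(\omega_Q,\nu)+O(d)$. So the point $Y'_P$ of the family $\eta'$ is $t\nu_P+O(d)$, where $\nu_P$ is the projection of $\nu$ to $\ag$ for a minimal parabolic subgroup of $P$. This projection is an average over the Weyl group of $M$. Hence the roots in $N_P$ are at least $t-O(d)$ on $Y'_P$.

For large $C$, Lemma~\ref{lem:HN} shows that $h_{\eta'}$ is convex, and so is $h_\eta$. By Lemma~\ref{lem:gamma}(2), $\Gamma_\kappa(x)$ is $0$ if some $\eta_Q$ is negative, and $1$ otherwise. For every $Q$ that satisfies the hypothesis of Lemma~\ref{lem:gap} we have
\begin{equation}\label{eq:eta}
\eta_Q=(\omega_Q,t\nu-\delta(x)).
\end{equation}

Suppose that $\Gamma_\kappa(x)=0$. Then $v\notin\Pi(\eta')$. Lemma~\ref{lem:HN} gives a $Q$ with $\eta_Q<0$ such that the roots in $N_Q$ are at least $t-O(d)$ on $v$. By \eqref{eq:eta}, $x\notin K_t$.

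Conversely, suppose that $x\notin K_t$. Take an apartment of $\B_M$ through $y$ and a chamber for which $v$ is dominant, so that $\delta(x)=v+O(d)$. Apply Lemma~\ref{lem:HN} to the minimal Levi subgroup, the Weyl orbit of $t\nu$ and the point $\delta(x)$. We obtain a maximal $Q$ with $(\omega_Q,\delta(x)-t\nu)>0$, such that the roots in $N_Q$ are at least $t$ on $\delta(x)$. They are then at least $t-O(d)$ on $v$. The roots of $M$ vanish on $v$, so $Q\supset M$. By \eqref{eq:eta}, $\eta_Q<0$, and $\Gamma_\kappa(x)=0$. \qed

\section{Inversion of orbital integrals}\label{sec:inv}

\pg The second assertion of the following theorem contains Theorem~\ref{thm:A}. We write $\mathcal R\varphi=\I^G_{r,s}(O(\varphi))$.

\begin{theorem}\label{thm:inv}
\begin{enumerate}
\item For every $\varphi\in\Sc(\g)$, every $x_0\in\B$ and every invariant distribution $\D$,
$$
\D(\mathcal R\varphi)=\int_\g\varphi\,\Theta_\D=\lim_{t\to\infty}\D\Big(\int_{K_t}E_x\varphi\,d\chi(x)\Big).
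$$
\item For $f\in V_{r,s}(\g)$ we have $\mathcal Rf\equiv f$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first equality follows from \eqref{eq:dual} and \eqref{eq:weyl}. The expression under the limit equals $\int\varphi\,\Theta_t$, where
$$\Theta_t(X)=\int_{K_t}F_x(X)\,d\chi(x).$$

Let $X$ be a regular element of the support of $\varphi$. Apply Lemma~\ref{lem:tube} with an integer $s'\geq s$ such that $\|\cdot\|_{x_0}\leq q^{s'}$ on this support. Then $x_0$, and every $x$ with $F_x(X)\neq0$, is within $O(d(X))$ of one flat of $X$. By Propositions~\ref{prop:geom} and~\ref{prop:indep}, there is a constant $C_1$ such that
\begin{equation}\label{eq:stat}
\Theta_t(X)=\Theta_\D(X)\qquad\text{for }t\geq C_1d(X).
\end{equation}

It remains to dominate $\Theta_t$. The intersection of $K_t$ with a facet is convex and has measure $0$ or $\pm1$. So $|\Theta_t(X)|$ is at most a constant times the number of facets $\sigma'$ that meet $K_t$ and satisfy $X\in L_{\sigma'}$. In the orbit of $\sigma$ this number is
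$$
\frac1{\vol(G_\sigma/A_G)}\int_{T\backslash G}\one_{L_\sigma}(g^{-1}X)\,\vol\{\tau\in T/A_G:\tau g\sigma\text{ meets }K_t\}\,dg.
$$
In the inner set, $H_T(\tau)$ varies in a ball of radius $O(1+t)$. By (H1),
$$|\Theta_t(X)|=O\big((1+t)^{\dim\B}|D(X)|^{-1/2}\big).$$
With \eqref{eq:stat} this gives $|\Theta_t(X)|=O\big(d(X)^{\dim\B}|D(X)|^{-1/2}\big)$, uniformly in $t$. By (H2) we may apply dominated convergence, which proves the first assertion.

For the second, we may assume by linearity that $f\in V_{x_0}$. Lemma~\ref{lem:star} then shows that the expression under the limit is $\D(f)$ for every $t$.
\end{proof}

\pg[An example. ---] Take $G=\mathrm{SL}(2)$ with $p$ odd, $r=s=0$, and let $\D$ be evaluation at $0$. Give $\g(\mathcal O_F)$ volume $1$. Then $F_\sigma$ is $q^3\one_{\ell_\sigma}$ for a vertex and $q^2\one_{\ell_\sigma}$ for an edge. So $\Theta_\D$ is supported on the topologically nilpotent elements.

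For such an $X$, counting vertices and edges gives $\Theta_\D(X)=-q^2$ in the elliptic case. Let $X$ be split, with eigenvalues of valuation $k\geq1$. The polytope of an edge of its apartment is that edge. The polytope of a vertex at distance $j\geq1$ from the apartment is a segment of length $2j$, and so is that of the edge leading from this vertex towards the apartment. Formula \eqref{eq:stable} gives
$$
\Theta_\D(X)=q^2\Big(1+\sum_{j=1}^k2j(q-1)q^{j-1}\Big)-q^3\sum_{j=1}^{k-1}2j(q-1)q^{j-1}=q^2(2q^k-1).
$$
In $\g(\mathcal O_F)$ the topologically nilpotent elements have volume $q^{-1}$, and the split ones with given $k$ have volume $\frac12(1-q^{-2})q^{-2k}$. The integral of $\Theta_\D$ over $\g(\mathcal O_F)$ is therefore $-q+(q+1)=1$, in agreement with Theorem~\ref{thm:inv}.

\section{Control of the level}\label{sec:level}

\pg Equation \eqref{eq:transfer} prescribes only the stable orbital integrals of $f^H$, and says nothing about its level. This section provides what is needed to deal with both points. The operators $\one_a$ and $\hone_b$ commute with the action of $G$, so they respect the relation $\equiv$.

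\begin{definition}
A pair $(r,s)$ with $r+s\geq0$ is \emph{adapted} to $(a,b)$ if
\begin{itemize}
\item[(A1)] for every $\varphi\in\Sc(\g)$ there is $f\in V_{r,s}(\g)$ with $\hone_b\one_a\varphi\equiv f$;
\item[(A2)] the operator $\hone_b$ commutes with every $E_\sigma$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:pointwise}
Let $(r,s)$ be adapted to $(a,b)$. Let $\D$ be an invariant distribution whose Fourier transform is supported in $\{\rho\leq q^b\}$. Then on $\{\rho\leq q^a\}$ the distribution $\D$ is represented by the function $\Theta_\D$ of \eqref{eq:stable}.
\end{theorem}

\begin{proof}
Let $\varphi=\one_a\varphi$. We have $\D\circ\hone_b=\D$. By (A2) and the limit formula of Theorem~\ref{thm:inv}, $\D(\mathcal R\varphi)=\D(\mathcal R\hone_b\varphi)$. Choose $f\equiv\hone_b\varphi$ as in (A1). The operator $\mathcal R$ depends only on orbital integrals, so $\mathcal R\hone_b\varphi=\mathcal Rf\equiv f$. Hence
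$$\int\varphi\,\Theta_\D=\D(\mathcal R\varphi)=\D(f)=\D(\hone_b\varphi)=\D(\varphi).\qedhere$$
\end{proof}

We now construct adapted pairs. The two arguments are in the spirit of the descent arguments of Howe and Harish-Chandra \cite{Ho,HC2} and of DeBacker \cite{DB1}, applied to a function and its Fourier transform together.

\pg[Any residual characteristic. ---] Fix a lattice $\Lambda\subset\g$, with norm $\|\cdot\|$, and put $\Lambda_j=\varpi^{-j}\Lambda$. Let $W(a,b)$ be the space of functions with support in $\Lambda_a$ and Fourier support in $\Lambda_b$.

\begin{proposition}\label{prop:any}
There are integers $c,c_0$ such that $(b+c,a+c)$ is adapted to $(a,b)$ whenever $a+b\geq c_0$.
\end{proposition}

\begin{lemma}\label{lem:box}
There are an integer $j\geq0$ and a number $\theta>0$ such that, for all large $m$, any two cosets $U,U'$ of $\Lambda_{-m}$ in $\Lambda$ satisfy at least one of the following conditions:
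\begin{itemize}
\item[(i)] $\|[X,Y]\|\geq\theta$ on $U\times U'$;
\item[(ii)] $\rho\geq\theta$ on $U$;
\item[(iii)] there is $g\in G$ with $gU\subset\Lambda_{-j-1}$ and $gU'\subset\Lambda_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Any element has conjugates arbitrarily close to its semisimple part. That part is conjugate into one of finitely many Cartan subalgebras, and $\rho$ is a norm on each of them. So there is $j$ such that every $Y$ with $\rho(Y)\leq\max_\Lambda\rho$ is conjugate into $\Lambda_j$.

Let $X,Y\in\Lambda$ commute, with $X$ nilpotent. Let $\lambda$ be a Jacobson--Morozov cocharacter for $X$. Its weights on the centralizer of $X$ are non-negative. So $\lambda(z)(X,Y)$ tends to a limit $(0,Y_0)$ as $z\to0$, and $\rho(Y_0)=\rho(Y)$. Hence some $g$ takes $(X,Y)$ into $\Lambda_{-j-1}\times\Lambda_j$.

Every point of $\Lambda\times\Lambda$ thus has a neighborhood on which one of the three conditions holds, for some $\theta$. We conclude by compactness.
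\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:any}]
Fix an integer $c_1\geq j+1$ with $\theta q^{c_1}\geq1$. Next fix $m$, large in terms of $\theta$. Finally take $c_0$ large in terms of $\theta$, $c_1$ and $m$. We claim that for $a'\geq a$, $b'\geq b$ and $\varphi\in W(a',b')$, the function $\hone_b\one_a\varphi$ is equivalent to an element of $W(a+c_1,b+c_1)$. We argue by induction on $a'+b'$.

Since $a'+b'\geq c_0$, we have $\Lambda_{b'-m}^\perp\subset\Lambda_{a'-m}$. Cutting $\varphi$ along the cosets of $\Lambda_{a'-m}$ therefore commutes with cutting $\hat\varphi$ along the cosets of $\Lambda_{b'-m}$. So we may assume that
\begin{equation}\label{eq:packet}
\operatorname{supp}\varphi\subset X+\Lambda_{a'-m}=\varpi^{-a'}U,\qquad
\operatorname{supp}\hat\varphi\subset Y+\Lambda_{b'-m}=\varpi^{-b'}U'.
\end{equation}

We first show that $\varphi\equiv0$ if (i) holds. Choose $Z$ of norm $O(\theta^{-1}q^{-a'-b'})$ such that $\zeta=\psi(-\langle[Z,X],Y\rangle)\neq1$, and put $u=\exp Z$. For $X'\in X+\Lambda_{a'-m}$, the vector $X''=uX'-X'$ satisfies
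$$
\|X''\|=O(\theta^{-1}q^{-b'}),\qquad\|X''-[Z,X]\|=O\big(\theta^{-1}q^{-b'}(q^{-m}+\|Z\|)\big).
$$
By our choice of $m$ and $c_0$, we get $X''\in\Lambda_{b'-m}^\perp$ and $X''-[Z,X]\in\Lambda_{b'}^\perp$. So $u$ preserves the coset $X+\Lambda_{a'-m}$, and
$$\varphi(uX')=\psi(-\langle X'',Y\rangle)\varphi(X')=\zeta\varphi(X').$$
Hence $\varphi\equiv0$.

Next, by compactness and homogeneity, the function $\one[\rho\leq q^a]$ on $\Lambda_{a+c_1}$ is invariant under $\Lambda_{a-m'}$ for some $m'$ independent of $a$. For large $c_0$ we have $\Lambda_{a-m'}^\perp\subset\Lambda_{b-m}$. So $\one_a$ preserves the conditions \eqref{eq:packet} when $a'\leq a+c_1$. In the same way $\hone_b$ preserves them when $b'\leq b+c_1$. Now assume that (i) fails. There are three cases.
\begin{itemize}
\item Suppose $a'>a+c_1$. If (ii) holds, then $\one_a\varphi=0$. If (iii) holds, a conjugate of $\varphi$ lies in $W(a'-j-1,b'+j)$, and the induction hypothesis applies.
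\item Suppose $a'\leq a+c_1$ and $b'>b+c_1$. Use Lemma~\ref{lem:box} with $U$ and $U'$ exchanged. If (ii) holds, then $\hone_b\one_a\varphi=0$, because $\one_a\varphi$ still satisfies \eqref{eq:packet}. If (iii) holds, a conjugate of $\varphi$ lies in $W(a'+j,b'-j-1)$, and the induction hypothesis applies.
\item Suppose $a'\leq a+c_1$ and $b'\leq b+c_1$. Then $\hone_b\one_a\varphi\in W(a',b')$.
\end{itemize}
This proves the claim. There is a constant $c$ such that $W(a+c_1,b+c_1)\subset V_{b+c,a+c}(\g)$, which gives (A1).

Under the Fourier transform, $E_\sigma$ becomes the projector onto the functions on $\ell_\sigma^\perp/L_\sigma^\perp$. Here $r-b=c$ is fixed. So, after increasing $c_0$, the function $\one[\rho\leq q^b]$ on $\ell_\sigma^\perp$ is invariant under $L_\sigma^\perp$, again by compactness and homogeneity. One $c_0$ serves for all $\sigma$, since there are finitely many orbits of facets. This gives (A2).
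\end{proof}

\pg[Large residual characteristic. ---]\label{pg:tame} For $x\in\B$ let $\mathrm{gr}_x\,\g=\bigoplus_t\g_{x,t}/\g_{x,t+}$. We call \emph{hypothesis} (T) the following three conditions, for all $x\in\B$.
\begin{itemize}
\item[(T1)] We have $\g_{x,t}^\perp=\g_{x,(-t)+}$ and $\rho\leq\|\cdot\|_x$.
\item[(T2)] For $t>0$ and $Z\in\g_{x,t}$ there is $u\in G$ such that $uX-X-[Z,X]\in\g_{x,(t+t')+}$ for all $t'$ and all $X\in\g_{x,t'}$.
\item[(T3)] Let $\bar X\in\g_{x,t}/\g_{x,t+}$ have a representative with $\rho<q^{-t}$. Then there are an apartment through $x$ and a vector $\lambda$ of it such that $\bar X$ has positive weight for $\lambda$, and the centralizer of $\bar X$ in $\mathrm{gr}_x\,\g$ has non-negative weights.
\end{itemize}
These conditions follow from the usual hypotheses of the homogeneity theorem \cite{DB1}. They hold when $p$ is large in terms of the absolute root datum, for a suitable choice of $\psi$ and of the bilinear form. See \cite{AR} for the form in (T1) and \cite{Ad} for (T2). In (T3) one takes the cocharacter of a graded $\mathfrak{sl}_2$-triple \cite{DB1,DB2}.

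\begin{proposition}\label{prop:tame}
Under hypothesis $(\mathrm T)$, the pair $(r,s)$ is adapted to $(a,b)=(s,r)$ whenever $r+s\geq0$. Moreover $\hone_r$ is the identity on $V_{r,s}(\g)$.
\end{proposition}

\begin{proof}
By (T1) we have $\hone_rE_\sigma=E_\sigma=E_\sigma\hone_r$. This gives (A2) and the last assertion.

For real $s',r'$, let $W_x(s',r')$ be the space of functions with support in $\g_{x,-s'}$ and Fourier support in $\g_{x,-r'}$. Let $\mathcal W(s',r')$ be the sum of these spaces over $x$, so that $\mathcal W(s,r)=V_{r,s}(\g)$. We shall prove that, if $r'+s\geq0$ and $\varphi\in\mathcal W(s',r')$, then $\one_s\varphi$ is equivalent to an element of $\mathcal W(s,r')$. Applying this statement and then its Fourier transform gives (A1).

Let $s_0$ be the infimum of the $s''\geq s$ such that $\one_s\varphi\equiv\one_s\varphi'$ for some $\varphi'\in\mathcal W(s'',r')$. We have $\g_{x',t'}\subset\g_{x,t}$ for $(x',t')$ near $(x,t)$, and $\B$ is compact modulo $G$. Hence $\mathcal W(s_0+\varepsilon,r')=\mathcal W(s_0,r')$ for small $\varepsilon>0$, and the infimum is attained. If $s_0=s$ we are done, since then $\one_s\varphi'=\varphi'$.

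Suppose that $s_0>s$, so that $r'+s_0>0$. Then $\varphi'$ is a finite sum of functions $\phi\in W_x(s_0,r')$, each with support in one coset $\bar X=X+\g_{x,(-s_0)+}$ and Fourier support in one coset $\bar Y=Y+\g_{x,(-r')+}$.
\begin{itemize}
\item Suppose $[\bar X,\bar Y]\neq0$. Choose $Z\in\g_{x,r'+s_0}$ with $\zeta=\psi(-\langle[Z,X],Y\rangle)\neq1$. The element $u$ of (T2) satisfies $\phi(uX')=\zeta\phi(X')$, so $\phi\equiv0$.
\item Suppose $\rho>q^s$ on $\bar X$. Then $\one_s\phi=0$.
\item Otherwise (T3) applies to $\bar X$, and $\bar Y$ centralizes $\bar X$. Put $x'=x+\varepsilon\lambda$ with $\varepsilon>0$ small. By \eqref{eq:norm} we have $\bar X\subset\g_{x',(-s_0)+}$ and $\bar Y\subset\g_{x',-r'}$. So $\phi\in\mathcal W(s'',r')$ for some $s''<s_0$.
\end{itemize}
This contradicts the definition of $s_0$.
\end{proof}

\section{The transfer}\label{sec:transfer}

\pg[The theorem of Waldspurger and Ng\^o. ---] The bilinear form on $\g$ determines one on $\h$ through the isomorphisms between their Cartan subalgebras. We choose matching measures on matching tori. Let $SO_Z$ denote the sum of the $O_{Z'}$ over the conjugacy classes in the stable class of $Z$. We use the following results, which follow from the fundamental lemma \cite{N} by \cite{W2,W3,W4}.
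\begin{itemize}
\item[(W1)] Every $f\in\Sc(\g)$ has a transfer $\varphi\in\Sc(\h)$, and $\hat\varphi$ is then a transfer of a constant multiple of $\hat f$.
\item[(W2)] If all the regular stable orbital integrals of $\varphi\in\Sc(\h)$ vanish, then so do those of $\hat\varphi$.
\end{itemize}

\pg[Stable inversion. ---] We now apply the previous sections to $H$.

\begin{proposition}\label{prop:stable}
Let $(r,s)$ be adapted to $(a,b)$ for $H$. Let $\varphi\in\Sc(\h)$ satisfy $SO_Z(\varphi)=0$ for $\rho(Z)>q^a$ and $SO_Y(\hat\varphi)=0$ for $\rho(Y)>q^b$. Put $\Phi(Z)=k(Z)^{-1}SO_Z(\varphi)$. Then
$$\varphi'=\hone_b\,\I^H_{r,s}(\Phi)$$
lies in $V_{r,s}(\h)$ and has the same stable orbital integrals as $\varphi$.
\end{proposition}

\begin{proof}
The first assertion follows from (A2). By (W2), the second reduces to showing that $SO_Y(\hat\varphi')=SO_Y(\hat\varphi)$ for every regular $Y$. If $\rho(Y)>q^b$, both sides vanish.

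Suppose that $\rho(Y)\leq q^b$, and put $\D(\phi)=SO_Y(\hat\phi)$. By Theorem~\ref{thm:pointwise}, $\Theta_\D$ represents $\D$ on $\{\rho\leq q^a\}$. By (W2), $\D$ kills every function whose stable orbital integrals vanish. Apply this to functions supported near two stably conjugate regular elements. It follows that $\Theta_\D$ is constant on almost every stable class in $\{\rho\leq q^a\}$.

Now $\Phi$ and $O(\one_a\varphi)$ are supported in $\{\rho\leq q^a\}$ and have the same sum over each stable class. The measure $\mu$ is compatible with stable conjugacy. Using \eqref{eq:dual} and \eqref{eq:weyl} we obtain
$$
\D(\varphi')=\D\big(\I^H_{r,s}(\Phi)\big)=\int\Phi\,\Theta_\D\,d\mu
=\int O(\one_a\varphi)\,\Theta_\D\,d\mu=\D(\one_a\varphi).
$$
The stable orbital integrals of $\varphi-\one_a\varphi$ vanish, so the last term equals $\D(\varphi)$.
\end{proof}

\pg[Proof of Theorem~\ref{thm:B}. ---] Let $\varphi$ be a transfer of $f$, given by (W1). Matching elements have the same spectral radius, and the $G$-regular elements are dense. So (W1) shows that $\varphi$ satisfies the hypotheses of Proposition~\ref{prop:stable}. By \eqref{eq:transfer}, the function $\Phi$ of that proposition equals $\Phi_f$ almost everywhere. The first part of the theorem now follows from Proposition~\ref{prop:any}, and the second from Proposition~\ref{prop:tame}. For the last assertion, (T1) for $G$ shows that any $f\in V_{r,s}(\g)$ satisfies the hypothesis with $a=s$ and $b=r$. \qed

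\pg[A uniform bound. ---] We end with an estimate that can be read off the formula.

\begin{corollary}\label{cor:bound}
Let $\Omega\subset\g$ be compact, and let $\Lambda\subset\g$ and $\Lambda_H\subset\h$ be lattices. There are a compact set $\Omega_H\subset\h$, an integer $j$ and constants $C,\varepsilon>0$ with the following property. For every $n\geq0$, any function $f$ supported in $\Omega$ and invariant under $\varpi^n\Lambda$ has a transfer $f^H$ that is supported in $\Omega_H$, is invariant under $\varpi^{n+j}\Lambda_H$, and satisfies
$$\|f^H\|_{L^{1+\varepsilon}}\leq C\,\|f\|_{L^\infty}.$$
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:B} with $a$ and $b-n$ equal to large constants. This gives the assertions on the support and on the invariance of $f^H$.

By (H1) for $G$, we have $|\Phi_f|=O(\|f\|_{L^\infty}|D^H|^{-1/2})$. By Lemma~\ref{lem:tube} and (H2), for small $\varepsilon$ the function $v_\sigma\Phi_f$ has norm $O(\|f\|_{L^\infty})$ in $L^{1+\varepsilon}(L_\sigma)$. The projector $E_\sigma$ does not increase this norm. On $V_\sigma$, the operator $\hone_b$ is convolution with the inverse Fourier transform of the characteristic function of $\ell_\sigma^\perp\cap\{\rho\leq q^b\}$. By homogeneity, the $L^1$ norm of this kernel does not depend on $b$.
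\end{proof}

\end{document}
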